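\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\rs{\widehat{\C}}
\newcommand\sfX{{\sf X}}
\newcommand\sfx{{\sf x}}
\newcommand\sfB{{\sf B}}
\newcommand\bA{{\mathbf A}}
\newcommand\bB{{\mathbf B}}
\newcommand\cC{{\mathcal C}}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\renewcommand\themainthm{\Alph{mainthm}}
\renewcommand\themaincor{\Alph{mainthm}}
\numberwithin{equation}{section}

\begin{document}
\title[Latt\`es lifts and graph attractors]{Correspondences on moduli space: Latt\`es lifts and graph attractors}
\author{Claude}
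\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a post-critically finite rational map with any number of marked points. We show that curves, and graphs of bounded complexity, reach a finite attractor in logarithmic time under iterated pullback, unless the iterates of the map contain Latt\`es covers of unbounded degree between subsurfaces. This applies, for instance, to all bicritical maps of degree at least three and to all maps with odd local degrees.

Bartholdi, Dudko and Pilgrim obtained the case of four points from a stronger statement about the correspondence on moduli space, which they conjectured to hold in every dimension. We prove their conjecture under an additional hypothesis, and disprove it in general by a map with five post-critical points.
\end{abstract}

\maketitle

\section*{Prologue}
Pilgrim has conjectured that, for a post-critically finite rational map other than a Latt\`es map, the iterated preimages of all simple closed curves end up in one finite set of isotopy classes; see~\cite{Pi}. Bartholdi, Dudko and Pilgrim~\cite{BDP} proved this when there are four marked points, for graphs of bounded complexity as well as for curves. Moduli space is then a Riemann surface, and they deduced their result from a theorem about correspondences on such surfaces.

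With more marked points, a map may act on a proper subsurface like a homeomorphism, or like a Latt\`es map, for arbitrarily many iterations. This paper separates the two phenomena. The first turns out to be harmless for curves and graphs. The second can make the theorem on correspondences fail.

\section{Introduction}
Throughout, $f$ is a rational map of degree at least two, and $P\subset\rs$ is a finite set with $\#P\ge4$ that contains the critical values and satisfies $f(P)\subseteq P$. We write $P_f\subseteq P$ for the post-critical set, $\Sigma=\rs\setminus P$, and $G$ for the pure mapping class group of $\Sigma$.

We study the two iterations of~\cite{BDP}. The \emph{complexity} of a finite graph in $\rs$ is its number of vertices and edges; points of $P$ on the graph count as vertices. An \emph{$M$-bounded orbit} is a sequence of graphs of complexity at most $M$ in which $\Gamma_{n+1}$ is isotopic rel $P$ to a subgraph of $f^{-1}(\Gamma_n)$. This includes the pullback of multicurves, trees and spines.

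Given a finite set $\sfX$ of isotopy classes of Thurston maps, an \emph{$\sfX$-ray} is a sequence $(g_n)$ in $G$ with
\[g_n^{-1}\circ f\circ g_{n+1}\in\sfX\qquad\text{for all }n.\]
Our $g_n$ is the inverse of the element $g^{(n)}$ of~\cite[\S7]{BDP}. The main theorem of~\cite{BDP} shows that if $\#P=4$ and $f$ is not a Latt\`es map, then for each $\sfX$ some finite subset of $G$ eventually contains every $\sfX$-ray. The same is conjectured for all $P$ in~\cite[\S1.3]{BDP}.

A \emph{hole} of a compact connected subsurface $Y\subset\Sigma$ is a component of $\rs\setminus Y$. A \emph{pillow} is such a subsurface with four distinguished holes, its \emph{corners}, each of which meets $P$. Let $Y'$ be a component of $f^{-k}(Y)$. Its corners are those holes whose boundary maps with degree one onto the boundary of a corner of $Y$. We call $Y'$ a \emph{clean lift} if all its corners meet $P$, and a \emph{Latt\`es lift} if in addition it has exactly four corners. In the latter case, collapsing the holes turns $Y'\to Y$ into a covering of orbifolds of signature $(2,2,2,2)$. We call $f$ \emph{Latt\`es-free} if the degrees of Latt\`es lifts are bounded independently of $Y$ and $k$.

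Let $|\Gamma|$ be two plus the least number of crossings of a graph isotopic to $\Gamma$ with a fixed ideal triangulation of $\Sigma$.

\begin{mainthm}[Graph attractors]\label{thm:graphs}
Assume that $f$ is Latt\`es-free. For every $M$ there are a constant $C$ and a finite set of isotopy classes of graphs that contains the term $\Gamma_n$ of every $M$-bounded orbit as soon as $n\ge C\log|\Gamma_0|$. In particular, there is a finite attractor for multicurves, for trees and for spines.
\end{mainthm}

\begin{maincor}\label{cor:classes}
Theorem~\ref{thm:graphs} applies, whatever the size of $P$, in each of the following cases:
\begin{enumerate}
\item every critical point of $f$ has odd local degree;
\item $f$ has two critical points and degree at least three;
\item $f$ is a polynomial;
\item $\#P_f\le4$ and the orbifold of $f$ is not $(2,2,2,2)$.
\end{enumerate}
\end{maincor}

For $\sfX$-rays we have one positive and one negative result.

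\begin{mainthm}[Attractors for $\sfX$-rays]\label{thm:rays}
Assume that no pillow has a clean lift under some iterate $f^{k_0}$. Then for each finite $\sfX$ there is a finite subset of $G$ that eventually contains every $\sfX$-ray. The assumption holds if $\#P=4$ and the orbifold of $f$ is not $(2,2,2,2)$.
\end{mainthm}

\begin{mainthm}[An escaping $\sfX$-ray]\label{thm:counter}
There are a rational map $f$ with exactly five post-critical points, a finite set $\sfX$, and an $\sfX$-ray for $P=P_f$ that takes infinitely many values.
\end{mainthm}

Thus the conjecture of~\cite[\S1.3]{BDP} fails already for moduli spaces of dimension two.

\subsection*{Remarks}
\begin{enumerate}
\item For four marked points, curve attractors were found in special cases in~\cite{KL,BHI,Sm,BHL} and in general in~\cite{BDP}. For larger $P$ they were known for maps with contracting virtual endomorphism~\cite{KPS}, for polynomials~\cite{Ne,BLMW} (with an exponential rate~\cite{WZ}), for critically fixed maps~\cite{Hl}, and for gluings of two polynomials~\cite{Wu}. Corollary~\ref{cor:classes} recovers the cases of four points and of polynomials. We do not claim that it recovers the others.

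\item For a general map, Kahn and Park~\cite{KP} show that the limit measures produced by a failure of Pilgrim's conjecture give no mass to geodesically recurrent foliations.

\item We do not settle Pilgrim's conjecture. It remains open for maps that are not Latt\`es-free, and the ray of Theorem~\ref{thm:counter} is not claimed to come from curves or graphs. Nor do we know whether Theorem~\ref{thm:rays} holds for all Latt\`es-free maps.
\end{enumerate}

\subsection{Outline of the proofs}
A very long curve or graph $\Gamma$ defines a measured lamination, by viewing the fixed triangulation from a marking in which $\Gamma$ is short. The part of this lamination without closed leaves survives on boundedly many sheets of $f^k$, so it decays exponentially. The closed leaves are curves $\alpha$ about which $\Gamma$ twists a large number $x_\alpha$ of times; we call them \emph{links}. Applying this twice, we find for the length $\ell$
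\[\ell(\Gamma)\approx x_\alpha\,x_\beta\,\ell(\beta),\]
where $\beta$ is a link of $\alpha$. Suppose that $\ell(\Gamma)$ grows at the largest possible exponential rate. Then $\ell(\beta)$ grows no faster, while $x_\alpha x_\beta$ decays because $\alpha$ and $\beta$ cross. This contradiction proves Theorems~\ref{thm:graphs} and~\ref{thm:rays}.

Several ideas here come from earlier work. Links are the roundabouts of~\cite{BDP}, and the decay of $x_\alpha x_\beta$ is a form of their estimate on consecutive roundabouts. That only annuli, homeomorphic pieces and Latt\`es pieces can escape contraction is proposed in~\cite[\S1.3]{BDP}, on the basis of~\cite{HSS}. Counting poles goes back to~\cite{DH}, limits along a Teichm\"uller ray are used as in~\cite{McM}, and averaging along orbits also appears in~\cite{KP}.

In Theorem~\ref{thm:counter}, a large Dehn twist keeps a pillow in place for $m$ steps, being divided by $6a$ at each of them. Inside the pillow a new twist is multiplied by $ab$ at each step, and it is then transferred to the original curve. This needs an arithmetic preparation, which by Selberg's theorem takes only about $m/5$ steps.

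\subsection{Table of contents}
\begin{enumerate}
\item[\S\ref{s:pillows}] treats pillows and proves Corollary~\ref{cor:classes}.
\item[\S\ref{s:curves}] collects estimates on curves.
\item[\S\ref{s:foliations}] treats foliations without closed leaves.
\item[\S\ref{s:links}] introduces links and lifts them.
\item[\S\ref{s:proof}] proves Theorems~\ref{thm:graphs} and~\ref{thm:rays}.
\item[\S\ref{s:counter}] proves Theorem~\ref{thm:counter}.
\end{enumerate}

\subsection{Conventions and notation}
\begin{itemize}
\item A \emph{curve} is an essential simple closed curve in $\Sigma$, up to isotopy. We write $i(\cdot,\cdot)$ for the intersection number and $T_\alpha$ for the Dehn twist about $\alpha$.
\item Constants $C$ may depend on $f,P,M,\sfX$, but never on the iterate $k$.
\item In \S\S\ref{s:links}--\ref{s:proof} we work in an ultrapower. For positive numbers, $A=O(B)$ means that $A/B$ is finite, $A=o(B)$ that it is infinitesimal, and $A\asymp B$ that both $A/B$ and $B/A$ are finite.
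\end{itemize}

\section{Pillows and their lifts}\label{s:pillows}
\begin{lem}\label{lem:corners}
Let $Y_k$ be a clean lift of a pillow $Y_0$ under $f^k$, and put $Y_j=f^{k-j}(Y_k)$. Then every $Y_j$ is a clean lift of $Y_0$. If $Y_j$ has $p_j$ corners and $Y_k\to Y_j$ has degree $e_j$, then
\[4\le p_j\le\#P\qquad\text{and}\qquad(p_j-4)e_j\le p_k-4.\]
Consequently, if $f$ is Latt\`es-free, the degrees of all clean lifts are bounded by a constant $E$.
\end{lem}
\begin{proof}
A corner of $Y_j$ that misses $P$ contains no critical value of $f^{k-j}$. Its preimages are discs missing $P$, and one of them is a corner of $Y_k$. This proves the first claim, and with it $p_j\le\#P$.

Collapse all holes to points. The corners of $Y_k$ are the unramified points above the corners of $Y_j$, so the Riemann--Hurwitz formula gives $2e_j-2\ge(p_je_j-p_k)/2$. This is the second inequality. For $j=0$ it gives $p_k\ge4$, and the same applies to each $Y_j$. Finally, if $j$ is the first index with $p_j>4$, then $Y_{j-1}$ is a Latt\`es lift and $e_j\le\#P$.
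\end{proof}

For a Latt\`es lift the estimate is an equality. So the boundary circles above corners have degree one or two, and the other boundary circles have degree one. If the lift has degree at least two, some circle has degree two.

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
If a circle has a lift of degree $j$ under $f^k$, the argument principle for the derivative shows that the number of critical points on either side of that lift, with multiplicity, is congruent to $j-1$ modulo two. In case~(1), $j$ is therefore odd. In case~(2), $j$ is a power of $\deg f$. In both cases Latt\`es lifts have degree one.

In case~(3), only one boundary circle of a lift lies above the boundary of the hole containing $\infty$. So Latt\`es lifts have degree at most two.

In case~(4), suppose that a Latt\`es lift $Y_k\to Y_0$ has degree greater than $4\deg f$. Then $Y_k$ is a Latt\`es lift of degree at least five of both $Y_0$ and $Y_1$. Above each of their corners there is a circle of degree two, so each corner meets $P_f$. Hence $\#P_f=4$, with one point in each corner, and $Y_1=f^{-1}(Y_0)$. It follows that $f$ maps $P_f$ to itself without ramification, and that all other points of $f^{-1}(P_f)$ are simple critical points. This is the excluded orbifold.
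\end{proof}

By Lemma~\ref{lem:corners}, the assumption of Theorem~\ref{thm:rays} passes to all $k\ge k_0$, and it implies that $f$ is Latt\`es-free. If $\#P=4$, the preimage of a pillow is connected, so clean lifts under $f^k$ have degree $(\deg f)^k$. With case~(4) above, this proves the last sentence of Theorem~\ref{thm:rays}.

Until the end of \S\ref{s:proof} we assume that $f$ is Latt\`es-free. In particular its orbifold is not $(2,2,2,2)$.

\section{Curves under pullback}\label{s:curves}
\subsection{Length and twisting}
Fix an ideal triangulation $\Delta$ of $\Sigma$ without loops, and let $K$ be its dual spine. For a closed loop $c$, let $\ell(c)$ be the least number of crossings with $\Delta$ in its free homotopy class.

The orbifold metric of $f$ is uniformly expanded away from the superattracting cycles~\cite[\S19]{Mil}. It dominates a multiple of the spherical metric and is comparable to it on $K$. So there is $\theta<1$ such that
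\begin{equation}\label{eq:branches}
\text{inverse branches of $f^k$ are spherically $C\theta^k$-Lipschitz along $K$.}
\end{equation}
A loop homotopic to a curve $c$ crosses each circle in a band around an edge $e$ of $\Delta$ at least $2i(c,e)$ times. Hence
\begin{equation}\label{eq:crofton}
\ell(c)\le C\cdot(\text{spherical length of any loop homotopic to $c$ in }\Sigma).
\end{equation}
For a curve $c'$ drawn in $\rs\setminus f^{-k}(P)$, these two facts give
\begin{equation}\label{eq:contract}
\ell(c')\le C\theta^k\,\ell(f^k\circ c').
\end{equation}

If $c$ crosses $\alpha$, let $\tw_\alpha(c)$ be its signed twisting about $\alpha$ relative to $\Delta$. In Dehn--Thurston coordinates based on a pants decomposition containing $\alpha$, it is, up to a bounded error, the difference between the ratios (twist coordinate)/(intersection number) of $c$ and of $\Delta$. We use the following standard properties; see~\cite{PH,Min}.
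\begin{enumerate}
\item[(T1)] $|\tw_\alpha(c)-\tw_\alpha(c')|\le i(c,c')+C$.
\item[(T2)] A multitwist along a multicurve containing $\alpha$, with exponent $n$ on $\alpha$, changes $\tw_\alpha(c)$ by $n$, up to an error $C$.
\item[(T3)] $(|\tw_\alpha(c)|-C)\,\ell(\alpha)\,i(\alpha,c)\le C\ell(c)$.
\end{enumerate}

\subsection{Multipliers}
Let $t_k(\alpha,\alpha')$ be the sum of the reciprocal degrees of those components of $f^{-k}(\alpha)$ that are isotopic to $\alpha'$.

\begin{lem}\label{lem:front}
There is $\theta_1<1$ such that $t_k(\alpha,\alpha')\le C_\alpha\theta_1^k$ for all $\alpha,\alpha',k$.
\end{lem}
\begin{proof}
The iterates of the pullback map $\sigma_f$ on Teichm\"uller space do not increase distances, and they converge locally uniformly to the fixed point $\star$; see~\cite{DH,BCT}. Choose $k_1$ such that $\sigma_f^{k_1}$ maps the unit ball about $\star$ into the ball of radius $1/2$. Put $r=1+\frac12\lfloor k/k_1\rfloor$. Then $\sigma_f^k$ maps the ball of radius $r$ into the unit ball.

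Let $y$ be the point at distance $r$ from $\star$ on the ray that pinches $\alpha$, so that $\Ext_y(\alpha)=e^{-2r}\Ext_\star(\alpha)$. By the Gr\"otzsch inequality,
\[t_k(\alpha,\alpha')\Ext_\star(\alpha')\le e^2\,t_k(\alpha,\alpha')\Ext_{\sigma_f^k(y)}(\alpha')\le e^{2-2r}\Ext_\star(\alpha).\]
It remains to note that $\Ext_\star(\alpha')$ is bounded below.
\end{proof}

Let $\bA,\bB$ be finite sets of curves with positive weights $x$. Let $Q(\bB,\bA)$ be the operator norm of the matrix $\big(\sqrt{x_\beta}\;i(\beta,\alpha)\sqrt{x_\alpha}\big)$. We say that $\bA'$ is \emph{dominated} by $\bA$ under $f^k$ if $x_{\alpha'}\le\sum_{\alpha\in\bA}t_k(\alpha,\alpha')x_\alpha$ for all $\alpha'\in\bA'$.

\begin{lem}[Crossing curves]\label{lem:pair}
If $\bA',\bB'$ are dominated by $\bA,\bB$ under $f^k$, then $Q(\bB',\bA')\le Q(\bB,\bA)$. Moreover, given $k$ and $R$ there is $\kappa<1$ with the following property. If all the numbers $i(\beta,\alpha)$ are at most $R$, then either $Q(\bB',\bA')\le\kappa\, Q(\bB,\bA)$, or some curve of $\bB'$ is a lift of degree at most $E$ of a curve of $\bB$.
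\end{lem}
\begin{proof}
Put a crossing pair $\beta\in\bB$, $\alpha\in\bA$ in minimal position. Let $\beta_j$ be the lifts of $\beta$ that belong to $\bB'$, with degrees $d_j$, and let $\alpha_l$ be the lifts of $\alpha$ that belong to $\bA'$, with degrees $e_l$. Let $\kappa(\beta,\alpha)$ be the best constant in
\[\sum_{j,l}i(\beta_j,\alpha_l)u_jv_l\le\kappa(\beta,\alpha)\,i(\beta,\alpha)\Big(\sum_jd_ju_j^2\Big)^{1/2}\Big(\sum_le_lv_l^2\Big)^{1/2}\qquad(u_j,v_l\ge0).\]
The fibre of each point of $\beta\cap\alpha$ has $d_j$ points on $\beta_j$ and $e_l$ points on $\alpha_l$. The Cauchy--Schwarz inequality in each fibre gives $\kappa(\beta,\alpha)\le1$.

Suppose that equality holds. Then the lifts of positive weight form a union of components of $f^{-k}(\beta\cup\alpha)$, and they are pairwise in minimal position in $\Sigma$. By Euler's formula, $\beta\cup\alpha$ has at least four bigon faces, and these meet $P$. Take four of them as the corners of a neighbourhood of $\beta\cup\alpha$. A component of positive weight has no unmarked bigon, so its neighbourhood is a clean lift. Hence some $d_j$ is at most $E$.

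For fixed $k$ and $i(\beta,\alpha)\le R$ there are finitely many configurations up to homeomorphism. So if no $d_j$ is at most $E$, all the constants $\kappa(\beta,\alpha)$ are at most some $\kappa<1$.

We may assume that equality holds in the definition of domination. Let $y,z$ be non-negative unit vectors realizing $Q(\bB',\bA')$. To a lift $\beta_j$ of $\beta$ that is isotopic to $\beta'$, assign $u_j=y_{\beta'}x_\beta/(d_j\sqrt{x_{\beta'}})$. The weights of all the lifts isotopic to $\beta'$ add up to $y_{\beta'}\sqrt{x_{\beta'}}$, and the numbers $U_\beta^2=\sum_jd_ju_j^2$ satisfy $\sum_\beta U_\beta^2/x_\beta=1$. Define $v_l$ and $V_\alpha$ in the same way from $z$. Then
\[Q(\bB',\bA')\le\sum_{\beta,\alpha}\kappa(\beta,\alpha)\,i(\beta,\alpha)U_\beta V_\alpha\le\max\kappa(\beta,\alpha)\cdot Q(\bB,\bA).\qedhere\]
\end{proof}

\section{Foliations without closed leaves}\label{s:foliations}
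Let $h=g^{-1}f^kg'$ with $g,g'\in G$. Its clean lifts have degree at most $E$; if there are none, we take $E=0$ in this section. Put $\Sigma_h=\rs\setminus h^{-1}(P)$. By means of $h$, the universal cover $\widetilde\Sigma$ of $\Sigma$ is also that of $\Sigma_h$.

Let $q$ be an integrable holomorphic quadratic differential on $\Sigma$ without vertical cylinders. Write $|d\xi|=|\operatorname{Re}\sqrt q|$ for its transverse measure, and use the same notation on covers. Suppose that $\rho$ is a pseudometric on $\widetilde\Sigma$ such that:
\begin{enumerate}
\item[(a)] $\rho$ is invariant under $\pi_1(\Sigma_h)$;
\item[(b)] $\rho(z,nz)=0$ whenever $n\in\pi_1(\Sigma_h)$ becomes trivial under the inclusion $\Sigma_h\subset\Sigma$;
\item[(c)] $\rho(z_1,z_2)\le A\int|d\xi|$ along every path from $z_1$ to $z_2$.
\end{enumerate}
In a flat chart, $\rho$ depends only on the horizontal coordinates. By Kirchheim's theorem~\cite{Ki}, for almost every $\xi$ there is $u(\xi)\in[0,A]$ with
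\begin{equation}\label{eq:kirchheim}
\rho(\xi_1,\xi_2)=u(\xi)\,|\xi_1-\xi_2|+o(|\xi_1-\xi|+|\xi_2-\xi|)\qquad\text{as }\xi_1,\xi_2\to\xi.
\end{equation}
Thus $u$ is a function on $\Sigma_h$, constant along vertical leaves, and the $\rho$-length of a path is at most $\int u\,|d\xi|$.

\begin{prop}[Few sheets survive]\label{prop:sheets}
Almost every point of $\Sigma$ has at most $E\,\#P$ preimages at which $u>0$. Hence, for every piecewise smooth graph or loop $\Gamma$,
\[\int_{h^{-1}(\Gamma)}u\,|d\xi|\le AE\,\#P\int_\Gamma|d\xi|.\]
\end{prop}
\begin{proof}
Normalize the area to one, and suppose that the first claim fails on a set $Z$ of positive area. Let $q_t$ be obtained from $q$ by stretching horizontally and contracting vertically by $e^t$. This does not change the area form. Call the zeros of $q$ and the points of $P$ singular.

\emph{Step 1: flat discs.} We find times $t_j\to\infty$ and embedded flat discs for $q_{t_j}$, of fixed radius and without singular points, whose concentric halves meet $Z$ in a definite area.

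Choose $r<1/4$ so small that, for all $t$, the $4r$-neighbourhood of the singular set has less than half the area of $Z$. A point outside this neighbourhood either is the centre of an embedded disc of radius $2r$, or lies in a cylinder whose circumference is at most $4r$ and less than its height. Two such cylinders cannot cross, so there are fewer than $\#P$ of them.

Suppose that one of them contains a definite part of $Z$. It is not vertical, so at some later time its circumference equals one, and its height is then bounded below. In either case, at some time $t'\ge t$ a definite part of $Z$ has a definite injectivity radius. A covering argument gives the disc.

\emph{Step 2: a limit pillow.} Uniformize the $j$th surface so that a point of $P$ is at $\infty$, the disc is centred at $0$, and $q_{t_j}=d\zeta^2$ at $0$. By Koebe's theorem the singular points stay away from $0$. After passing to a subsequence they converge, and away from their limits $q_{t_j}$ converges to a non-zero rational differential $q_\infty$ of area at most one. So $q_\infty$ has only simple poles. There are at least four, and each is a limit of points of $P$.

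Remove very small discs about the limits of the singular points, and take the discs at four poles as corners. For large $j$ this is a pillow $Y$, which meets $Z$ in a definite area. After passing to a further subsequence, neither the covering $h^{-1}(Y)\to Y$ nor the set of holes of its components that meet $P$ depends on $j$.

The indicator function of $\{u>0\}$ is constant on vertical leaves. A horizontal translation of bounded length for $q_t$ has length $O(e^{-t})$ for $q$, so it changes this function on a set whose area tends to zero. Along a subsequence, the indicator therefore tends in measure to $0$ or to $1$ on each component $Y'$ of $h^{-1}(Y)$. Call $Y'$ \emph{live} in the second case. By the choice of $Z$, the degrees of the live components add up to more than $E\,\#P$.

\emph{Step 3: live components are clean.} Suppose that a corner of a live component $Y'$ misses $P$. Near this corner the limit flat structure is that of $\C/\pm1$ near $0$. For a small fixed $s$ and for $s/2<\epsilon<s$, the horizontal segment from $-s+i\epsilon$ to $s+i\epsilon$ is closed up by a vertical segment into a loop around the corner. The same holds for $q_{t_j}$ when $j$ is large, after a small adjustment of the endpoints.

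These loops are trivial in $\Sigma$. By (b) and (c), the two ends of each horizontal segment, lifted to $\widetilde\Sigma$, are at $\rho$-distance zero. The segments fill a definite area and have $q$-length $O(e^{-t_j})$. By~\eqref{eq:kirchheim}, the points with $u>0$ that lie on such a segment have area tending to zero. This contradicts the assumption that $Y'$ is live.

So every live component has degree at most $E$, and at least four of its holes meet $P$. There are at most $\#P$ disjoint subsurfaces of this kind, which contradicts Step~2.
\end{proof}

\section{Links}\label{s:links}
\subsection{Markings and orbits}
A graph is \emph{filling} if it is connected and each of its faces contains at most one point of $P$. The preimage of a filling graph is filling.

\begin{lem}\label{lem:complete}
If $\Gamma$ is a subgraph of a filling graph $\Theta$, there is a filling graph between $\Gamma$ and $\Theta$ whose complexity is bounded in terms of $\#P$ and the complexity of $\Gamma$.
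\end{lem}
\begin{proof}
First add arcs of $\Theta$ to make $\Gamma$ connected. Suppose that a face contains two points of $P$. If one of them lies on $\Theta$, join it to the graph by an arc of $\Theta$. Otherwise a cycle of $\Theta$ separates them. Add an arc of this cycle that separates them in the face or, if the cycle lies inside the face, add the cycle and a connecting arc. This is needed at most $\#P$ times.
\end{proof}

Fix a finite set $\cC$ of curves that fills $\Sigma$. A \emph{marking} is a set $g\cC$ with $g\in G$. Lengths and intersection numbers of markings are sums over their curves, and their twisting about $\alpha$ is that of any member crossing $\alpha$. Only finitely many $g$ have $\ell(g\cC)$ below a given bound.

Filling graphs of complexity at most $M$ form finitely many $G$-orbits. Write each as $g\Gamma^*$, with $\Gamma^*$ in a finite transversal, and attach to it the marking $g\cC$. The curves of this marking are homotopic to loops that run at most $C$ times along each edge of the graph, avoiding marked vertices by small circles. Along an $M$-bounded orbit the elements $g$ form an $\sfX$-ray, for a finite $\sfX$ that depends only on $f$ and $M$; see~\cite[\S7]{BDP}.

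From now on, an \emph{orbit} $\Gamma_0,\Gamma_1,\dots$ is either a sequence of curves, each a lift of the previous one, or a sequence of markings $g_n\cC$ of the following kind. For Theorem~\ref{thm:graphs}, the markings are attached to an $M$-bounded orbit of filling graphs. For Theorem~\ref{thm:rays}, $(g_n)$ is any $\sfX$-ray. By~\eqref{eq:contract}, we always have $\ell(\Gamma_{n+1})\le C\ell(\Gamma_n)$.

\subsection{Frames}
We now pass to the ultrapower. Let $\Gamma$ be a curve or marking whose length $L$ is infinite. A \emph{frame} for $\Gamma$ is a mapping class $g$ such that $g^{-1}\Gamma$ is standard and $\ell(gc)=O(L)$ for every standard loop $c$. The marking $g\cC$ has the frame $g$. For a curve $\Gamma$, Lemma~\ref{lem:complete} applied to $\Gamma\subset\Gamma\cup K$ gives a filling graph of bounded complexity with $O(L)$ crossings with $\Delta$, and hence a frame.

In a frame, the Dehn--Thurston coordinates of $g^{-1}\Delta$ are $O(L)$. Dividing them by $L$ gives a measured lamination $\lambda$, with
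\[\ell(gc)=\big(i(\lambda,c)+o(1)\big)L\qquad\text{for all standard loops }c.\]
It has compact support because $\Delta$ has boundedly many ends.

A \emph{link} of $\Gamma$ is a curve $\alpha$ crossing $\Gamma$ such that $x_\alpha=|\tw_\alpha(\Gamma)|$ is infinite and $x_\alpha\ell(\alpha)\asymp L$.

\begin{lem}\label{lem:links}
In any frame $g$, the curves $g^{-1}\alpha$, for $\alpha$ a link, are exactly the closed leaves of $\lambda$ that cross $g^{-1}\Gamma$. Up to an infinitesimal, the weight of $g^{-1}\alpha$ is $x_\alpha\ell(\alpha)/L$.
\end{lem}
\begin{proof}
If $\alpha$ is a link, then (T1) and (T3) show that $i(\alpha,gc)$ is finite for every standard curve $c$. So $g^{-1}\alpha$ is standard.

Now let $g^{-1}\alpha$ be any standard curve crossing $g^{-1}\Gamma$, and include it in a pants decomposition. Along it, $g^{-1}\Delta$ has intersection number $\ell(\alpha)$ and a twist coordinate $\tau$ with $|\tau|/\ell(\alpha)=x_\alpha+O(1)$. The curve is a closed leaf exactly when $\ell(\alpha)=o(L)$ and $|\tau|\asymp L$, and its weight is then the standard part of $|\tau|/L$.
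\end{proof}

In particular the links form a multicurve. We define the \emph{residual length}
\[\nu(\Gamma)=\ell(\Gamma)-\sum_{\text{links }\alpha}x_\alpha\,\ell(\alpha)\,i(\alpha,\Gamma).\]
Let $\lambda^\circ$ be $\lambda$ without its closed leaves. In any frame, $\nu(\Gamma)/L$ is infinitely close to $i(\lambda^\circ,g^{-1}\Gamma)$.

\subsection{How links lift}
\begin{prop}\label{prop:lift}
Let $\Gamma_0,\dots,\Gamma_k$ be an orbit with $k$ standard, $L=\ell(\Gamma_0)$ infinite and $\ell(\Gamma_k)\asymp L$. Put $t=t_k(\Gamma_0,\Gamma_k)$ for curves and $t=1$ for markings.
\begin{enumerate}
\item We have $t\,\nu(\Gamma_k)\le C\theta^kL$. In the setting of Theorem~\ref{thm:rays}, we assume here that $k\ge k_0$.
\item If $\nu(\Gamma_0)=o(L)$, then every link $\alpha'$ of $\Gamma_k$ satisfies
\[x_{\alpha'}\le(1+o(1))\sum_{\text{links $\alpha$ of }\Gamma_0}t_k(\alpha,\alpha')\,x_\alpha.\]
\end{enumerate}
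\end{prop}
\begin{proof}
Let $g$ be a frame for $\Gamma_0$, and choose $g'$ such that $h=g^{-1}f^kg'$ is standard. This is possible because the maps $g^{-1}f^k$ fall into finitely many classes modulo precomposition. For markings we take $g=g_0$ and $g'=g_k$. By~\eqref{eq:contract}, $g'$ is a frame for $\Gamma_k$.

Let $\alpha$ range over the images under $g$ of the closed leaves of $\lambda$. Choose a multitwist $T=\prod T_\alpha^{n_\alpha}$ that cancels the twist coordinates along these leaves, with the exponents rounded to multiples of $(\deg f^k)!$. Then $T^{-1}g$ defines the lamination $\lambda^\circ$, still normalized by $L$, and $|n_\alpha|=x_\alpha+O(1)$ for links. Moreover
\[Tf^k=f^kT',\qquad T'=\prod_{\alpha'}T_{\alpha'}^{n_{\alpha'}},\qquad n_{\alpha'}=\sum_\alpha t_k(\alpha,\alpha')\,n_\alpha.\]
Thus $T^{-1}g$ and $T'^{-1}g'$ are again related by $h$. The curves along which $T'$ twists are standard in the frame $g'$ and have length $o(L)$. So the laminations defined by $g'$ and by $T'^{-1}g'$ differ only in closed leaves. With $\Gamma_k^\circ=T'^{-1}\Gamma_k$, this gives
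\begin{equation}\label{eq:nu}
\nu(\Gamma_k)\le\ell(\Gamma_k^\circ)+o(L).
\end{equation}

We prove (2). The assumption and~\eqref{eq:contract} give $\ell(\Gamma_k^\circ)=o(L)$, so (T3) gives $\tw_{\alpha'}(\Gamma_k^\circ)=o(x_{\alpha'})$. Being a closed leaf, $\alpha'$ crosses no curve that is standard in the frame $g'$ and has length $o(L)$. Hence (T2) applies to $T'$, and $x_{\alpha'}=(1+o(1))|n_{\alpha'}|$. Finally, a curve with a lift crossing $\Gamma_k$ must cross $\Gamma_0$, so only links of $\Gamma_0$ contribute to $n_{\alpha'}$.

We prove (1). We may assume $\lambda^\circ\ne0$, since otherwise $\ell(\Gamma_k^\circ)=o(L)$. Let $q$ be the quadratic differential on $\Sigma$ with vertical foliation $\lambda^\circ$, see~\cite{HM}. Let $\pi_1(\Sigma)$ act on the tree $\widetilde K$ through $T^{-1}g$. Divide distances by $L$, and take the ultralimit at a vertex that the generators move by $O(L)$. The result is an $\R$-tree with length function $i(\lambda^\circ,\cdot)$. An irreducible minimal action is determined by its length function~\cite{CM}, so the minimal subtree is the vertical leaf space of $q$ on $\widetilde\Sigma$.

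By means of $f^k$, regard $\widetilde\Sigma$ as the universal cover of $\rs\setminus f^{-k}(P)$. Lift the inclusion of this surface in $\Sigma$ to a map $\iota\colon\widetilde\Sigma\to\widetilde\Sigma$, and give the target the spherical path metric. By~\eqref{eq:branches}, $\iota$ is $C\theta^k$-Lipschitz on $\widetilde K$. The distance between images under $\iota$, divided by $L$, therefore defines a pseudometric $\rho$ on the leaf space. It satisfies (a)--(c) of \S\ref{s:foliations}, with $A=C\theta^k$. By~\eqref{eq:crofton}, every standard loop $c$ in $\Sigma_h$ that is homotopic in $\Sigma$ to a curve satisfies
\begin{equation}\label{eq:u}
\ell(T'^{-1}g'c)\le\Big(C\int_cu\,|d\xi|+o(1)\Big)L.
\end{equation}
We combine this with Proposition~\ref{prop:sheets} and~\eqref{eq:nu}, in three cases.

For curves, $g^{-1}\Gamma_0$ has a representative of transverse measure at most two. At least $t$ components of its preimage are isotopic to $g'^{-1}\Gamma_k$, and we sum~\eqref{eq:u} over them.

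For markings attached to graphs, the curves of $\cC$ run at most $C$ times along the edges of $h^{-1}(\Gamma^*)$, with $\Gamma^*$ in the finite transversal. The differentials with $i(\lambda^\circ,\cC)\le1$ form a compact set, so $\int_{\Gamma^*}|d\xi|\le C$.

In the setting of Theorem~\ref{thm:rays}, $h$ has no clean lift, so $u=0$ almost everywhere.
\end{proof}

\section{Proof of Theorems~\ref{thm:graphs} and~\ref{thm:rays}}\label{s:proof}
\begin{thm}\label{thm:half}
There are $k$ and $R_0$ such that every orbit satisfies $\ell(\Gamma_k)\le\max\{R_0,\ell(\Gamma_0)/2\}$.
\end{thm}

Together with $\ell(\Gamma_{n+1})\le C\ell(\Gamma_n)$, this gives $\ell(\Gamma_n)\le C\max\{1,2^{-n/k}\ell(\Gamma_0)\}$. Theorem~\ref{thm:rays} follows, and so does Theorem~\ref{thm:graphs} for filling graphs.

Now let $(\Gamma_n)$ be any $M$-bounded orbit. Apply Lemma~\ref{lem:complete} to the union of $\Gamma_0$, $K$ and some connecting arcs. We obtain a filling graph $\widehat\Gamma_0\supseteq\Gamma_0$ whose marking has length at most $C|\Gamma_0|$. Inductively, the lemma gives filling graphs of uniformly bounded complexity with $\Gamma_{n+1}\subseteq\widehat\Gamma_{n+1}\subseteq f^{-1}(\widehat\Gamma_n)$. A graph contains only finitely many isotopy classes of graphs of complexity at most $M$, so Theorem~\ref{thm:graphs} follows. It remains to prove Theorem~\ref{thm:half}.

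\subsection{Orbits of maximal growth}
Put
\[s(k)=\lim_{R\to\infty}\ \sup\Big\{\log\frac{\ell(\Gamma_k)}{\ell(\Gamma_0)}:\ \Gamma_0,\dots,\Gamma_k\text{ an orbit with }\ell(\Gamma_k)\ge R\Big\}.\]
This sequence is subadditive, so $\chi=\lim s(k)/k=\inf s(k)/k$ exists. Theorem~\ref{thm:half} holds if $\chi<0$. We assume $\chi\ge0$ and derive a contradiction.

For each $m$, choose an orbit with $m$ steps, with all lengths at least $m$, and with total logarithmic growth at least $m\chi-1$. Let $\Omega$ be the ultraproduct of the sets $\{1,\dots,m\}$, with its Loeb probability measure~\cite{Lo}. The shift $n\mapsto n-1$ preserves this measure. Each $n\in\Omega$ gives a curve or marking $\Gamma_n$ of infinite length $L_n$. The sets and functions used below come from internal ones by countable operations and projections, so they are measurable.

The standard part $\varphi(n)$ of $\log(L_n/L_{n-1})$ is bounded above, and truncating it from below shows that $\int\varphi\ge\chi$. In particular it is finite almost everywhere. Its Birkhoff sums of length $k$ are at most $s(k)$. By the ergodic theorem, for almost every $n$,
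\begin{equation}\label{eq:rate}
L_{n-k}\asymp L_n\ \text{ for all standard }k,\qquad\text{and}\qquad\frac1k\log\frac{L_n}{L_{n-k}}\longrightarrow\chi.
\end{equation}
Here and below, limits in $k$ are limits of standard parts. We restrict attention to an invariant set of full measure on which~\eqref{eq:rate} holds.

\begin{lem}\label{lem:annular}
We have $\nu(\Gamma_n)=o(L_n)$. Every link $\alpha'$ of $\Gamma_n$ of infinite length satisfies $\nu(\alpha')=o(\ell(\alpha'))$.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:lift}(1), $\nu(\Gamma_n)/L_n\le C\theta^kL_{n-k}/L_n$ for all large $k$. The right side tends to zero by~\eqref{eq:rate}.

By Proposition~\ref{prop:lift}(2), some link $\alpha$ of $\Gamma_{n-k}$ then has $x_{\alpha'}\le C\,t_k(\alpha,\alpha')x_\alpha$. We have $x_{\alpha'}=O(x_\alpha)$, $\ell(\alpha')=O(\ell(\alpha))$ and $x_{\alpha'}\ell(\alpha')\asymp x_\alpha\ell(\alpha)$, so $\ell(\alpha')\asymp\ell(\alpha)$. Applying Proposition~\ref{prop:lift}(1) to the orbit of curves from $\alpha$ to $\alpha'$ gives
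\[x_{\alpha'}\nu(\alpha')\le C\theta^kx_\alpha\ell(\alpha)\le C\theta^kL_{n-k}.\]
Letting $k\to\infty$, we obtain $x_{\alpha'}\nu(\alpha')=o(L_n)$.
\end{proof}

So $\Gamma_n$ has a link, and each of its links of infinite length has a link in turn.

\subsection{Good times}
Let $\alpha$ range over the links of $\Gamma_n$, and $\beta$ over the links of these. If $\beta$ crosses several of the $\alpha$, their twisting numbers about $\beta$ differ by $O(1)$, by (T1). We use any of them as $x_\beta$. Consider the non-zero numbers among
\[1,\quad L_n,\quad x_\alpha,\quad\ell(\alpha),\quad x_\beta,\quad\ell(\beta),\quad i(\beta,\alpha).\]
There are finitely many. Let $R(n)$ be the largest \emph{finite} ratio between two products of at most three of them. Choose a standard $R$ such that $R(n)\le R$ on a set of measure greater than $0.9$, and call these times \emph{good}. Below, constants $C_R$ may depend on $R$.

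Let $\Omega_k$ be the set of $n$ such that $n$ and $n-k$ are good and $L_n\ge\theta^{k/2}L_{n-k}$. By~\eqref{eq:rate} it has positive measure for all large $k$. Fix such a $k$, large in terms of $R$ as required below. Then fix $n\in\Omega_k$ whose backward orbit returns to $\Omega_k$ with positive frequency. We only consider times $j\le n$ at finite distance from $n$.

Choose a link $\alpha_*$ of $\Gamma_n$. Let $\bA_j$ be the set of links $\alpha$ of $\Gamma_j$ with $x_\alpha\asymp x_{\alpha_*}$, weighted by the $x_\alpha$. All of them have $\ell(\alpha)\asymp\ell(\alpha_*)$. In the sum of Proposition~\ref{prop:lift}(2), a non-zero term has $\ell(\alpha')=O(\ell(\alpha))$, and hence $x_\alpha=O(x_{\alpha'})$. The terms with $x_\alpha=o(x_{\alpha'})$ may be dropped. So every $\bA_j$ is non-empty and, up to a factor $1+o(1)$, dominated by $\bA_{j-N}$ under $f^N$, for every standard $N$.

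\subsection{Conclusion of the proof}
Suppose first that $\ell(\alpha_*)$ is finite. If $n-N$ is good, the curves of $\bA_{n-N}$ have length at most $R$, so they lie in a fixed finite set. By Lemma~\ref{lem:front},
\[L_n\le Rx_{\alpha_*}\le C_R\,\theta_1^N\sum_{\alpha\in\bA_{n-N}}x_\alpha\le C_R\,\theta_1^NL_{n-N}.\]
This holds for infinitely many $N$, which contradicts~\eqref{eq:rate}.

Suppose now that $\ell(\alpha_*)$ is infinite, and choose a link $\beta_*$ of $\alpha_*$. Let $\bB_j$ be the set of links $\beta$ of members of $\bA_j$ with $x_\beta\asymp x_{\beta_*}$. All of them have $\ell(\beta)\asymp\ell(\beta_*)$. Each member of $\bA_j$ is a lift of a member of $\bA_{j-N}$, and Proposition~\ref{prop:lift}(2) applies to this orbit of curves by Lemma~\ref{lem:annular}. As before, $\bB_j$ is non-empty and dominated by $\bB_{j-N}$, up to a factor $1+o(1)$. By (T1) and (T3), $i(\beta,\alpha)$ is finite for all $\beta\in\bB_j$ and $\alpha\in\bA_j$.

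Put $Q_j=Q(\bB_j,\bA_j)$ and $\Lambda_j=\max_{\beta\in\bB_j}\ell(\beta)$. By the definition of good times,
\begin{equation}\label{eq:product}
C_R^{-1}L_j\le\Lambda_jQ_j^2\le C_RL_j\qquad\text{if $j$ is good.}
\end{equation}
Lemma~\ref{lem:pair} gives $Q_j\le(1+o(1))Q_{j-N}$ for all $j$ and $N$.

Let $j\in\Omega_k$. Suppose that a curve of $\bB_j$ is a lift under $f^k$, of degree at most $E$, of a curve of $\bB_{j-k}$. Then~\eqref{eq:contract} gives $\Lambda_j\le C_R\theta^k\Lambda_{j-k}$, and~\eqref{eq:product} gives $L_j\le C_R\theta^kL_{j-k}$. For $k$ large in terms of $R$, this contradicts the definition of $\Omega_k$. So the other alternative of Lemma~\ref{lem:pair} holds:
\[Q_j\le\kappa\,Q_{j-k}\qquad\text{for all }j\in\Omega_k,\]
with a standard $\kappa<1$ that depends only on $k$ and $R$.

There is $c>0$ such that, for large $N$, the interval $[n-N,n]$ contains at least $cN$ non-overlapping blocks $[j-k,j]$ with $j\in\Omega_k$. Hence $Q_n\le2\kappa^{cN}Q_{n-N}$.

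Every curve of $\bB_n$ is a lift of a curve of $\bB_{n-N}$. If $\Lambda_n$ is infinite, the definition of $s(N)$ gives $\Lambda_n\le2e^{s(N)}\Lambda_{n-N}$. If it is finite, then $\Lambda_n\le R$. Since $s(N)\ge0$, in both cases~\eqref{eq:product} yields
\[L_n\le C_R\,e^{s(N)}\kappa^{2cN}L_{n-N}\]
whenever $N$ is large and $n-N$ is good. By~\eqref{eq:rate}, $\chi\le\chi+2c\log\kappa$. This contradiction proves Theorem~\ref{thm:half}.\qed

\section{Proof of Theorem~\ref{thm:counter}}\label{s:counter}
\subsection{The map}
We consider spheres with five marked points, labelled $w,p,x,y,z$. A \emph{flag} is a pair of disjoint curves $\gamma$ and $\beta$ that surround $\{p,x\}$ and $\{y,z\}$ respectively. We use three ways of covering one flagged sphere by another.

For the first two, normalize $w=0$ and $p=\infty$. Choose the roots of $y$ and $z$ in the same lift of the disc that $\beta$ bounds around them, and put $\varrho=e^{2\pi i/3}$. The maps, and the points $(w,p,x,y,z)$ of their sources, are
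\begin{align*}
s_1(\zeta)&=\zeta^2,&&(-\sqrt y,\ \infty,\ \sqrt x,\ \sqrt y,\ \sqrt z),\\
s_2(\zeta)&=\zeta^3,&&(\varrho^2\sqrt[3]y,\ \varrho\sqrt[3]x,\ \sqrt[3]x,\ \sqrt[3]y,\ \sqrt[3]z).
\end{align*}

For the third, let $X(\tau,\omega)$ be the quotient of $\C$ by the maps $\zeta\mapsto\pm\zeta+2m+2n\tau$, marked by $(w,p,x,y,z)=(\omega,0,1,\tau,1+\tau)$. If $0<\im\omega<\im\tau$, the horizontal lines below and above $\omega$ give the \emph{straight} flag. For odd positive $a,b$ and $j\in\Z$, multiplication by $a$ induces a map of degree $ab$,
\[s_3\colon X\big(b\tau/a,\ (\omega+2j)/a\big)\longrightarrow X(\tau,\omega).\]

In each case, one lift of $\gamma$ and one lift of $\beta$ form the flag of the source. For $s_3$ both flags are straight.

\begin{prop}\label{prop:fixed}
For large odd $b$ and $a=b+2$, these choices can be made so that $f=s_1\circ s_2\circ s_3$ maps a flagged sphere to itself.
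\end{prop}
\begin{proof}
Put $q=e^{\pi i\tau}$, and start from $X(\tau,\omega)$ with $q$ small. As $q\to0$ the points $y$ and $z$ merge. In the normalization $(w,p,y)=(0,\infty,1)$, the point $x$ tends to $r=\cos^2(\pi\omega/2)$.

Let $\omega$ run along the half-line $\frac12+i[0,\infty)$, and take $\sqrt r=-\cos(\pi\omega/2)$. The value of $r$ for the source of $s_1$ is $r_1=(1+\sqrt r)/2$, which has argument in $[0,\pi)$. In the source of $s_2$, the point $p$ is a cube root $\sigma$ of $r_1$; we take the one with argument in $[2\pi/3,\pi)$. The value of $r$ for this source is
\[r_2=(2-\sigma-\sigma^{-1})/3.\]
It avoids $[0,1]$, because $|\sigma|<1$ when $\arg\sigma=2\pi/3$. So $r_2=\cos^2(\pi S/2)$ with $\im S>0$ along the whole half-line. Far up the half-line, $\gamma$ and its lift are short, so the straight flag lifts to the straight flag. By continuity this also holds near $(q,\omega)=(0,\frac12)$, provided that $\im\omega>0$.

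The cross-ratio $(y-z)(p-x)/\big((y-p)(z-x)\big)$ is a holomorphic function of $q$ with a simple zero at $0$. At $(q,\omega)=(0,\frac12)$, the two covers multiply it by a number of modulus
\[\frac{\sqrt3\,|1-r|\,|\sigma|}{12\,|1-\sigma|\,|1-\varrho^2\sigma|}.\]
Here $r=1/2$ and $|\sigma|^3=\sin^2(\pi/8)$, so $|\sigma|<0.6$ and the modulus is less than one. Hence the source of $s_1\circ s_2$ is $X(\tau+F,S)$, where $F$ and $S$ are holomorphic functions of $(q,\omega)$ near $(0,\frac12)$ and $F_0=F(0,\frac12)$ has positive imaginary part.

Put $\eta=\frac12\im F_0$. Choose $\epsilon$ such that $|F-F_0|\le\eta$ and $\im S>0$ when $|q|\le\epsilon$ and $|\omega-\frac12|\le\epsilon$. Choose $j$ with $|2j/a-\frac12|\le1/a$. For large $b$, the map
\[(\tau,\omega)\longmapsto\Big(\frac ba(\tau+F),\ \frac{S+2j}a\Big)\]
sends the polydisc $|\tau-bF_0/2|\le b\eta/2$, $|\omega-\frac12|\le\epsilon$ into itself; for the first coordinate, note that its distance from $bF_0/2$ is at most $\frac ba(b\eta/2+\eta)=b\eta/2$. By Brouwer's theorem there is a fixed point. It has $\im\omega=\im S/a>0$, so its straight flag is preserved.
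\end{proof}

The map $f$ fixes $x,y,z$, sends $p$ to $x$, and sends $w$ to $y$. Its critical values are exactly these five points, so they form $P=P_f$. Put $d=ab$ and $D=6a$, and take $b$ so large that $d^{4/5}>D$.

\subsection{Two kinds of steps}
On a flagged sphere, write $T=T_\gamma$. The curves disjoint from $\beta$ that meet $\gamma$ twice form two $T$-orbits. Those in the first bound discs $Y_n=T^nY_0$, which contain $x,y,z$ and omit $w,p$. Those in the second, $c_n=T^nc_0$, surround $\{w,x\}$. They lift as follows.

\begin{enumerate}
\item Under $s_1$, the disc $Y_n$ has two homeomorphic lifts. For one parity of $n$, one lift is a disc $Y_{n'}$ and the other contains only $w$. For the other parity, the lifts are bounded by $\beta$ and by a curve $c_{n'}$.

\item Under $s_2$, for one class of $n$ modulo $3$, one of the three lifts of $Y_n$ is a disc $Y_{n'}$ and the other two contain one marked point each.

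\item The curve $c_n$ surrounds an arc from $0$ to $x$. The preimage of this arc under $s_2$ is a tripod with $x$ and $p$ at two of its tips. For one class of $n$ modulo $3$, the sector between these two legs contains the unmarked cube root of $y$. Then $c_n$ lifts to $\gamma$, with degree three.

\item In $X(\tau,\omega)$, the disc $Y_n$ is the complement of a neighbourhood of the segment from $\omega$ to an even integer. For one class of $n$ modulo $a$, a lift of this segment under $s_3$ joins the marked points $w$ and $p$. Then $s_3^{-1}(Y_n)$ is a disc $Y_{n'}$ with unmarked discs removed.
\end{enumerate}

The twist $T^2$ lifts to $T$ under $s_1$, and $T^3$ lifts to $T$ under $s_2$; under both maps $T_\beta$ lifts to $T_\beta$. Under $s_3$, $T^a$ lifts to $TT_\beta^{b-1}$ and $T_\beta^a$ lifts to $T_\beta^b$. So the congruence conditions above can be imposed one after another, and
\begin{equation}\label{eq:TD}
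T^D\circ f=f\circ TT_\beta^{b-1}.
\end{equation}

Let $Y=Y_0$, and let $H<G$ be the group of mapping classes supported in $Y$. It is the pure braid group on three strands, and it contains $T_\beta$. Collapse the complement of $Y$ to a point, and pass to the torus that doubly covers the resulting four-pointed sphere. This identifies $H$ modulo its centre with $\Gamma(2)/\pm1$, where $\Gamma(2)<\SL_2(\Z)$ is the congruence subgroup. We write $\bar h$ for the matrix of $h$, and ignore signs. We choose the basis so that its first vector $e_1$ represents a curve $c\subset Y$ surrounding $\{x,y\}$.

We say that $g$ \emph{steps to} $g'$ if $g^{-1}fg'\in\sfX$. The finite set $\sfX$ will be enlarged finitely many times.

\subsubsection*{Latt\`es steps}
By (1), (2) and (4) there are integers $u,u'$ such that, for $f_1=T^{-u}fT^{u'}$, one component of $f_1^{-1}(Y)$ is $Y$ with unmarked discs removed. The other components lie in discs with at most one marked point. On the four-pointed sphere, $f_1$ is given by an integer matrix $A\equiv I\pmod2$ of determinant $d$. In a basis that begins with $\beta$, this matrix is triangular with diagonal entries $a$ and $b$.

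The elements $h_1$ of a finite-index subgroup of $H$ lift under $f_1$ to elements $h_1'\in H$, with $\bar h_1A=A\bar h_1'$. Let $\sfB$ be a finite set of matrices, let $h\in H$, and let $\bar h'\in\Gamma(2)$ satisfy $\bar h^{-1}A\bar h'\in\sfB$. Write $h=h_1r$, with $r$ in a finite transversal. Then $(\bar h_1')^{-1}\bar h'$ lies in a finite set, so we may represent $\bar h'$ by $h'=h_1'r'$ with $r'$ in a finite set. Hence $h^{-1}f_1h'=r^{-1}f_1r'$ lies in a finite set. By~\eqref{eq:TD}, for all $n\in\Z$,
\begin{equation}\label{eq:lattes}
T^{u+Dn}h\quad\text{steps to}\quad T^{u'+n}\,T_\beta^{(b-1)n}h'.
\end{equation}

\subsubsection*{Exit steps}
Choose $v$ such that $Y_v$ falls in the second case of (1) and the resulting curve $c_{n'}$ lifts to $\gamma$ as in (3). Then $v\not\equiv u\pmod D$. Let $\lk,\lk'\colon H\to\Z$ be the linking numbers of the strands $x,y$ and of the strands $y,z$; thus $\lk(T_c)=1$.

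For $h\in H$, the class $T^vhT^{-v}$ lifts under $s_1$ to $T_{c_{n'}}^{\lk(h)}T_\beta^{\lk'(h)}$. If $3a$ divides $\lk(h)$ and $a$ divides $\lk'(h)$, it therefore lifts under $f$ to $T^{\lk(h)/3a}$ times a power of $T_\beta$. These $h$ form a subgroup of finite index. By~\eqref{eq:TD}, for all $h\in H$ and $n\in\Z$,
\begin{equation}\label{eq:exit}
T^{v+Dn}h\quad\text{steps to}\quad T^{n+\lfloor\lk(h)/3a\rfloor}\,T_\beta^{n_1}\quad\text{for some }n_1\in\Z.
\end{equation}

\subsection{Steering in the modular group}
Let $J=\operatorname{diag}(1,d)$. Let $\mathcal M$ be the set of integer matrices of determinant $d$ that are congruent to $I$ modulo $2$.

\begin{lem}\label{lem:steer}
There is a finite set $\sfB\subset\mathcal M$ with the following property. Let $m\ge10$ and $l=2\lceil m/10\rceil$. Let $A_0,\dots,A_{m-1}\in\mathcal M$ be such that $A_l\cdots A_{m-1}$ has coprime entries. Then every $h_0\in\Gamma(2)$ extends to a sequence $h_0,\dots,h_m$ in $\Gamma(2)$ such that $h_k^{-1}A_kh_{k+1}$ lies in $\sfB$ for all $k$, and equals $J$ for $k\ge l$.
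\end{lem}
\begin{proof}
Let $\Z_d$ be the $d$-adic integers, and let $\mu$ be the Haar probability measure on $\mathbb K=\SL_2(\Z_d)$. Choose a finite set $\mathcal R\subset\mathcal M$ that meets all left and right cosets of $\Gamma(2)$ in $\mathcal M$. By Selberg's theorem, the groups $\SL_2(\Z/d^n)$ form a family of expanders for any finite generating set of $\Gamma(2)$; see~\cite[\S4.4]{Lu}. So there is a finite symmetric set $W\subset\Gamma(2)$ such that
\[\mu(UW)\ge\min\{d^{30}\,\#\mathcal R\;\mu(U),\ 2/3\}\]
for all compact open $U\subseteq\mathbb K$. Put $\sfB=\mathcal RW\cup W\mathcal R\cup\{J\}$.

For each $h\in\mathbb K$ there is $R\in\mathcal R$ with $A_k^{-1}hR\in\mathbb K$, and the map $h\mapsto A_k^{-1}hR$ preserves Haar measure. Hence the set of $h'\in\mathbb K$ with $h^{-1}A_kh'\in\sfB$ for some $h\in U$ has measure at least $\min\{d^{30}\mu(U),2/3\}$. The same holds with the roles of $h$ and $h'$ exchanged.

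Let $U$ be the class of $h_0$ modulo $d^m$, and let $V=\{h\in\mathbb K:he_1\in A_l\cdots A_{m-1}\Z_d^2\}$. The set $V$ is non-empty because the product has coprime entries. Both sets have measure at least $d^{-3m}$. After $l/2$ steps forward from $U$, and $l/2$ steps backward from $V$, we reach two sets of measure at least $2/3$, which must meet. This gives $\hat h_0\in U,\ \hat h_1,\dots,\ \hat h_l\in V$ with $B_k=\hat h_k^{-1}A_k\hat h_{k+1}\in\sfB$. For $k\le l$ put
\[h_k=(A_0\cdots A_{k-1})^{-1}h_0B_0\cdots B_{k-1}.\]
Then $h_k\equiv\hat h_k\pmod{d^{m-k}}$. The entries of $h_k$ lie in both $\Z[1/d]$ and $\Z_d$, so $h_k\in\Gamma(2)$. Moreover $h_l\in V$.

For $i\le m-l$, the lattice $A_l\cdots A_{l+i-1}\Z^2$ has index $d^i$ and contains the primitive vector $h_le_1$. It therefore equals $h_lJ^i\Z^2$, and we may take $h_{l+i}=(A_l\cdots A_{l+i-1})^{-1}h_lJ^i$.
\end{proof}

\subsection{The escaping ray}
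Call an integer $N$ \emph{$0$-ready} if $N\equiv v\pmod D$. Call it \emph{$m$-ready} if $N=u+Dn$ and $u'+n$ is $(m-1)$-ready. The $m$-ready integers form one class modulo $D^{m+1}$. Since $u\not\equiv v\pmod D$, these classes are pairwise disjoint.

We claim that, for large $m$, every $T^Nh$ with $N$ $m$-ready and $h\in H$ leads in $m+1$ steps to some $T^{N'}h'$ with $N'$ $(m+1)$-ready and $h'\in H$.

We first take $m$ steps of type~\eqref{eq:lattes}. The successive values $n_k$ of $n$ depend only on $N$. Put $A_k=A\bar T_\beta^{-(b-1)n_k}$. A product of $i$ of these matrices is triangular with coprime diagonal entries $a^i$ and $b^i$, so Lemma~\ref{lem:steer} applies. It gives steps $g_0=T^Nh,\ g_1,\dots,\ g_m$ with $g_m=T^{N_0}h_m$, where $N_0$ is $0$-ready and $h_m\in H$.

For $k\ge l$, the map $\sfx_k=g_k^{-1}fg_{k+1}$ acts on $Y$ with matrix $J$. So $c$ has $d$ lifts of degree one isotopic to $c$, and no other essential lift. Thus $T_c\circ\sfx_k=\sfx_k\circ T_c^d$. Choose any digits $0\le\epsilon_k<d$, and put $j_l=0$ and $j_{k+1}=dj_k+\epsilon_k$. Replacing $g_k$ by $g_kT_c^{j_k}$ for $k\ge l$ replaces $\sfx_k$ by $\sfx_kT_c^{\epsilon_k}$, which we include in $\sfX$. We can therefore reach
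\[T^{N_0}h_mT_c^j\qquad\text{for every }0\le j<d^{m-l}.\]

Now take the step~\eqref{eq:exit}. As $j$ varies, the resulting exponent $N'$ of $T$ takes at least $d^{m-l}/3a$ consecutive values. Since $m-l\ge\frac45m-2$ and $d^{4/5}>D$, this exceeds $D^{m+2}$ for large $m$. So $N'$ can be chosen $(m+1)$-ready, which proves the claim.

Concatenating these paths gives an $\sfX$-ray that contains, for every large $m$, an element $T^Nh$ with $N$ $m$-ready and $h\in H$. This element sends $Y$ to $Y_N$, and the integers $N$ are distinct for distinct $m$. So the ray takes infinitely many values, and Theorem~\ref{thm:counter} is proved.\qed

\end{document}
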